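\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\ee}{\mathbf e}
\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\newcommand{\vc}{\mathbf c}
\newcommand{\Proof}{\noindent{\sl Proof} }
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\bf On the growth of the Iwasawa $\lambda$-invariant with the prime}
\bigskip

Let $F$ be an abelian number field. For an odd prime $p$, let $\lambda_p(F)$ be the $\lambda$-invariant of the cyclotomic $\Z_p$-extension of $F$, and let $\lambda_p^-(F)$ be its minus part. Greenberg's conjecture predicts that the two are equal. The minus part is a sum of invariants $\lambda(\theta)$, where $\lambda(\theta)$ is the order at $T=0$ of the reduction of the Iwasawa power series $f(T,\theta)$ of an even character $\theta$. This order is finite by the theorem of B.~Ferrero and L.~Washington (\cite{FW}). One would like to know how fast it can grow with $p$.

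S.~Rosenberg (\cite{ROS}) obtained an explicit bound from W.~Sinnott's proof (\cite{SIN}) of that theorem. If $d$ is the prime-to-$p$ part of the conductor of $\theta$, B.~Angl\`es improved it to (\cite{ANG}, Theorem 4.5):
\begin{equation}\label{ang}
\lambda(\theta)<\Big(\frac{p-1}{2}\,\phi(d)\Big)^{\phi(p-1)}.
\end{equation}
For $d=1$, L.~Jin and J.~Lee (\cite{JL}) have recently replaced the right-hand side by $\big((p-1)^2/4\phi(p-1)\big)^{\phi(p-1)/2}$. These proofs need a power of $p$ large enough to separate all short combinations of the $(p-1)$th roots of unity, so the bounds they give are at least exponential in $\phi(p-1)$.

In this paper we go below the exponential range. For every imaginary abelian field $F$ we prove (Corollary \ref{cor}):
$$\lambda_p^-(F)<\exp\big(C_F\,p^{1-1/[F:\Q]}(\log p)^7\big).$$
This comes from a bound which is uniform in $\theta$ (part 1) of Theorem \ref{main}). For a quadratic field $F$, real or imaginary, of conductor $d$, we obtain a linear bound (Theorem \ref{quad}):
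$$\lambda_p(F)<p\qquad\text{for all } p\geq Cd^2(\log d)^{12}.$$
For $\Q(\zeta_p)$ we show that, for every $\varepsilon>0$, all but at most $\varepsilon p$ of the characters satisfy $\lambda(\theta)<\exp(Cp^{1-\varepsilon}(\log p)^7)$ (part 2) of Theorem \ref{main}).

If $\lambda(\theta)$ is large, a certain sum of $(p-1)/2$ small real step functions takes integer values on a large cyclic $p$-group. In the quadratic case the sum is typically less than $1$, and a comparison of sizes suffices. H.~Geng and S.~Zhai (\cite{GZ}) used such a comparison for elliptic curves over $\Q$, and obtained $\mu=0$ and $\lambda<\exp(p^{4/5})$ for large $p$. In general the sum is much larger than $1$, and we must show instead that it is not concentrated on the integers (Theorem \ref{nonint}). At the levels we use, the roots of unity may satisfy accidental additive congruences, and we cannot exclude these. We count them (Proposition \ref{count}). The count combines an argument of J.~Katz and L.~Trevisan on locally decodable codes (\cite{KT}) with the spread lemma of \cite{ALWZ} and \cite{FKNP}.

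These results remain far from the very slow growth that one expects. We do not improve (\ref{ang}) for the largest of the invariants $\lambda(\theta)$ of $\Q(\zeta_p)$, and we bound the plus part only for quadratic fields.

\section{Notations}

Let $p$ be an odd prime. We put $\LL=\log p$ and $m=(p-1)/2$, and we fix a set $S$ of representatives of $\mu_{p-1}/\{\pm1\}$ in $\Z_p^*$. We write $v_p$ for the $p$-adic valuation, $\omega$ for the Teichm\"uller character and $\phi$ for Euler's function. The constants $C, C_1, C_2$ and those implied by $O$ and $\ll$ are absolute. We fix embeddings of $\overline\Q$ into $\mathbb C$ and $\mathbb C_p$.

We identify $\Q_p/\Z_p$ with $\Z[1/p]/\Z\subset\R/\Z$, and we put $G_n=p^{-n}\Z_p/\Z_p$. For $y\in\R/\Z$, let $\ee(y)=e^{2\pi iy}$, and let $\|y\|$ be the distance from $y$ to the nearest integer. The symbol $\E$ denotes an average.

Put $N=p^5$. A {\sl vector} is a family $\vb=(b_\eta)_{\eta\in S}$ of integers with $|b_\eta|\leq N$. Its {\sl size} $|\vb|$ is the cardinality of its support. We set:
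$$s(\vb)=\sum_{\eta\in S}b_\eta\eta\in\Z_p,\qquad w(\vb)=\prod_{b_\eta\neq0}\frac1{|b_\eta|},\qquad W=\sum_{0<|b|\leq N}\frac1{|b|}.$$
Thus $W\leq11\LL$ for $p\geq11$. The group $\mu_{p-1}$ acts on vectors by signed permutations of the coordinates, in such a way that $s(\zeta\vb)=\zeta s(\vb)$. It permutes the coordinates transitively.

Let $\varphi:\R/\Z\to\mathbb C$ have total variation at most $v$, and let $\widehat\varphi(b)$ be its Fourier coefficients. Let $\varphi^\sharp$ be its convolution with the Fej\'er kernel of degree $N$. We will use the following standard facts:

\noindent- $|\varphi-\widehat\varphi(0)|\leq v$, and $|\widehat\varphi(b)|\leq v/(2\pi|b|)$ for $b\neq0$;

\noindent- the average of $\varphi$ on $G_n$ differs from $\widehat\varphi(0)$ by at most $vp^{-n}$;

\noindent- $\varphi^\sharp$ has variation at most $v$, and $\int|\varphi-\varphi^\sharp|\ll v(\log N)/N$.

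\section{Preliminaries}

In this section and the next, $p$ is larger than a suitable absolute constant, and $J$ is an integer such that:
\begin{equation}\label{J}
5\sqrt p\leq J\leq\phi(p-1).
\end{equation}
We call a set $D\subset\mu_{p-1}$ {\sl dissociated} if its subsets have pairwise distinct sums modulo $p^{2J}$. The proof of the next lemma uses linear recurrences, in the spirit of \cite{KON}.

\begin{Lemma}\label{diss}
There is a dissociated subset of $\mu_{p-1}$ with $J$ elements.
\end{Lemma}
\Proof Let $D$ be a dissociated set of the largest possible cardinality $k$, and suppose that $k<J$. By maximality, each $\eta\in\mu_{p-1}$ is congruent modulo $p^{2J}$ to a combination of elements of $D$ with coefficients $0,\pm1$. Since $p^{2J}>p^{2k}$, the box principle gives $x\in G_{2J}\setminus\{0\}$ with $\|\xi x\|\leq p^{-2}$ for all $\xi\in D$. Hence $\|\eta x\|\leq k/p^2$ for all $\eta\in\mu_{p-1}$.

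Let $\zeta$ generate $\mu_{p-1}$, and let $y_i\in\Q$ be the representative of $\zeta^ix$ with $|y_i|\leq k/p^2$. The set $\{1,\zeta,\dots,\zeta^k\}$ is not dissociated. So there is a non-zero polynomial $P=\sum_{j\leq k}P_jX^j$, with coefficients $0,\pm1$, such that $P(\zeta)\equiv0\pmod{p^{2J}}$. For each $i$, the number $\sum_jP_jy_{i+j}$ is an integer of absolute value at most $k(k+1)/p^2<1$. It is therefore zero.

The sequence $(y_i)$ is thus annihilated by $P$ and by $X^{p-1}-1$, hence by their monic greatest common divisor $Q\in\Z[X]$. This gives $Q(\zeta)x=0$. But $\deg Q<\phi(p-1)$, so $Q$ is a product of cyclotomic polynomials whose indices are proper divisors of $p-1$. Hence $Q(\zeta)\in\Z_p^*$ and $x=0$, a contradiction. $\diamondsuit$

\medskip
Let $\beta\in\Z_p\setminus\{0\}$. We say that $X\subset S$ {\sl captures} $\beta$ if some vector $\vb$ supported in $X$ satisfies $s(\vb)\equiv\beta\pmod{\beta p^{2J}}$. For $0\leq u\leq1$, let $X_u$ be the random subset of $S$ which contains each element independently with probability $u$. The following lemma adapts the argument of \cite{KT}.

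\begin{Lemma}\label{capt}
For every $\beta\in\Z_p\setminus\{0\}$, the probability that $X_u$ captures $\beta$ is at most $9\LL um/J$.
\end{Lemma}
\Proof Let $\rho$ be this probability. By the action of $\mu_{p-1}$, it is unchanged when $\beta$ is multiplied by an element of $\mu_{p-1}$. Let $D$ be given by Lemma \ref{diss}. For $X\subset S$, let $D(X)$ be the set of $\xi\in D$ such that $X$ captures $\xi\beta$.

The subsets of $\beta D(X)$ have pairwise distinct sums modulo $\beta p^{2J}$. Each of these sums is congruent to a combination of the elements of $X$ with integer coefficients bounded by $JN$. Therefore:
$$2^{\#D(X)}\leq(2JN+1)^{\#X}\leq p^{6\#X}.$$
So $\#D(X)\leq9\LL\,\#X$. Taking expectations for $X=X_u$ gives $\rho J\leq9\LL um$. $\diamondsuit$

\medskip
We will also need the spread lemma, in the form due to K.~Frankston, J.~Kahn, B.~Narayanan and J.~Park.

\begin{Proposition}\label{spread}
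There is an absolute constant $K\geq1$ with the following property. Let $Z$ be a random subset of $S$ and let $q>0$. Assume that $\Pr(Y\subset Z)\leq q^{\#Y}$ for all $Y\subset S$, and that $u=Kq\log m\leq1$. Then, with probability at least $1/2$, the set $X_u$ contains a set which $Z$ takes with positive probability.
\end{Proposition}
\Proof The hypothesis implies that the increasing family generated by the values of $Z$ has fractional expectation-threshold at most $q$. Now apply \cite{FKNP}, Theorem 1.1. $\diamondsuit$

\section{Some properties of the additive relations between roots of unity}

For $k\geq1$, put:
$$\nu(k)=2J(1+\LL\log k).$$
A non-zero vector $\vb$ is called {\sl null} if $v_p(s(\vb))\geq\nu(|\vb|)$. A null vector is called {\sl primitive} if it is not the sum of two null vectors with disjoint supports. Observe that:

\noindent- every null vector is a sum of primitive vectors with disjoint supports;

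\noindent- no vector of size one is null, since $v_p(b)\leq5$ for $0<|b|\leq N$;

\noindent- the set of primitive vectors is stable under $\mu_{p-1}$.

\noindent We let the precision $\nu(k)$ grow with $k$ because a partial sum of a relation can be non-zero and still very close to zero. Put:
$$R=100K\,\frac pJ\,\LL^3,\qquad A_k=\sum_{\vb\ \text{primitive},\ |\vb|=k}w(\vb).$$
Note that $R\geq W$.

\begin{Proposition}\label{count}
For $3\leq k\leq m$, we have $A_k\leq mWe^{2k}R^{k-1}$.
\end{Proposition}
\Proof We may assume that $A_k>0$. Put $j=\lceil k/\LL\rceil$, so that $1\leq j<k$ and:
\begin{equation}\label{gap}
\nu(k)-\nu(k-j)=2J\LL\log\frac k{k-j}\geq2J\LL\,\frac jk\geq2J.
\end{equation}
Let $\va$ be a vector with $j\leq|\va|\leq k$. A {\sl completion} of $\va$ is a vector $\vc$, with support disjoint from that of $\va$, such that $\va+\vc$ is primitive of size $k$. Let $c(\va)$ be the sum of $w(\vc)$ over the completions of $\va$. Put:
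$$M=\max_{j\leq|\va|\leq k}c(\va)R^{|\va|-k}>0,$$
and let $\va$ attain this maximum. We claim that $|\va|>k-j$.

Suppose the contrary. Then $\va$ and its completions all have sizes between $j$ and $k-j$. If we had $v_p(s(\va))\geq\nu(k-j)$, then $\va$ and any completion $\vc$ would both be null, and $\va+\vc$ would not be primitive. Hence $\beta=-s(\va)$ satisfies $v_p(\beta)<\nu(k-j)$. By (\ref{gap}), the support of every completion captures $\beta$.

Choose a completion $\vc$ at random with probability $w(\vc)/c(\va)$, and let $Z$ be its support. Let $Y\subset S$. We have $\Pr(Y\subset Z)=0$ unless $Y$ is disjoint from the support of $\va$ and $\#Y\leq k-|\va|$. In the latter case, the maximality of $\va$ gives:
$$\Pr(Y\subset Z)=\sum_{\va'\text{ of support }Y}w(\va')\frac{c(\va+\va')}{c(\va)}\leq\Big(\frac WR\Big)^{\#Y}.$$
Put $u=K(W/R)\log m$. By the choice of $R$ we have $9\LL um/J<1/2$, and in particular $u<1$. By Proposition \ref{spread}, $X_u$ captures $\beta$ with probability at least $1/2$. This contradicts Lemma \ref{capt} and proves the claim.

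Trivially $c(\va)\leq(mW)^{k-|\va|}$. Since $W\leq R$, the claim gives $M\leq m^{j-1}$. Every primitive vector of size $k$ extends some vector of size $j$, so:
$$A_k\leq(mW)^jMR^{k-j}\leq m^{2j-1}WR^{k-1}.$$
Finally $m^{2(j-1)}\leq m^{2k/\LL}\leq e^{2k}$. $\diamondsuit$

\medskip
Null vectors of size two need a sharper estimate. Let $\mathcal P$ be the set of ordered pairs $(b,b')$ of positive integers which occur as the absolute values of the two entries of such a vector. The box principle argument below is of the kind used in \cite{BKS} and in \cite{GZ}, Lemma 3.1.

\begin{Lemma}\label{two}
${}$\par
\noindent 1) For $(b,b')\in\mathcal P$, there is a permutation $\eta\mapsto\eta'$ of $S$ with the following property. If a null vector of size two has entry $\pm b$ at $\eta$ and $\pm b'$ as its other entry, then that entry is at $\eta'$, and its sign is determined by the sign of the first.\par
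\noindent 2) We have:
$$\sum_{(b,b')\in\mathcal P,\ \gcd(bb',6)=1}\frac1{bb'}\leq\frac{\pi^2}{18}.$$
\end{Lemma}
\Proof Suppose that $v_p(b\eta\pm b'\eta')\geq\nu(2)$, with $\eta\neq\eta'$ in $S$. Since $\nu(2)\geq2J+5$, the ratio $r=b/b'$ is a $p$-adic unit and $r\equiv\mp\eta'/\eta\pmod{p^{2J}}$. Reducing modulo $p$ gives 1), and shows that $r\neq1$.

Suppose that two such ratios $r_1,r_2$ are multiplicatively independent. The numbers $r_1^ir_2^j$, with $0\leq i,j\leq\sqrt p$, are more than $p-1$ in number, and they lie in $\mu_{p-1}$ modulo $p^{2J}$. So two of them are congruent. Their quotient is a fraction different from $1$ and congruent to $1$ modulo $p^{2J}$. Its numerator and denominator are at most $N^{2\sqrt p}\leq p^{2J}$, which is impossible.

The ratios coming from pairs prime to $6$, if there are any, therefore generate a cyclic group. Write a generator as $r_0/r_0'$ in lowest terms; then $r_0r_0'\geq5$. Up to order, the pairs in 2) have the form $(ar_0^i,a{r_0'}^i)$ with $i\geq1$ and $\gcd(a,6)=1$. So the sum is at most:
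$$2\sum_{\gcd(a,6)=1}a^{-2}\sum_{i\geq1}5^{-i}=\frac{\pi^2}{18}.\ \diamondsuit$$

We come to the result on which our bounds rest.

\begin{Theorem}\label{nonint}
There is an absolute constant $p_0$ such that the following holds for $p\geq p_0$. For $\eta\in S$, let $h_\eta:\R/\Z\to\R$ have total variation at most $t_\eta$. Put:
$$t=\max_\eta t_\eta,\qquad\Sigma=\sum_\eta t_\eta^2,\qquad V(b)=\sum_\eta|\widehat h_\eta(b)|^2,\qquad V=V(1).$$
Let $\gamma>0$, and assume that:\par
\noindent a) $V(b)=0$ if $\gcd(b,6)>1$, and $V(b)\leq V/b^2$ for all $b\neq0$;\par
\noindent b) $V\geq\gamma\Sigma$;\par
\noindent c) $t\geq1/p$ and $t/\gamma\leq\LL^{-10}$.\par
\noindent Then, for every integer $n\geq3p\sqrt{t/\gamma}\,\LL^6$, there is $x\in G_n\setminus\{0\}$ such that:
$$\sum_{\eta\in S}h_\eta(\eta x)\notin\Z.$$
\end{Theorem}
\Proof We have $V\leq\Sigma$, hence $\gamma\leq1$. By c), $\gamma\geq t\geq1/p$, hence $V\geq p^{-3}$. We take:
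$$J=\big\lceil p\sqrt{t/\gamma}\,\LL^4\big\rceil.$$
Condition (\ref{J}) holds, because $\sqrt p\,\LL^4\leq J\leq p/\LL+1$ and $\phi(p-1)\gg p/\log\LL$. Moreover:
\begin{equation}\label{small}
n\geq\nu(m),\qquad tR^2\ll\gamma\LL^{-2}.
\end{equation}

Suppose that the conclusion fails. Put $\varphi_\eta=\ee(h_\eta)$. Then $\prod_\eta\varphi_\eta(\eta x)=1$ for all non-zero $x\in G_n$. The functions $\varphi_\eta$ and $\varphi_\eta^\sharp$ are bounded by $1$ and have variation at most $2\pi t_\eta$. By the facts recalled in Section 1, the average of $|\varphi_\eta-\varphi_\eta^\sharp|$ on $G_n$ is $O(\LL p^{-5})$. Therefore:
\begin{equation}\label{one}
I:=\E_{x\in G_n}\prod_{\eta\in S}\varphi^\sharp_\eta(\eta x)=1+O(\LL p^{-4}).
\end{equation}
We will show that $|I|\leq e^{-V}$. Since $V\geq p^{-3}$, this contradicts (\ref{one}).

By a), $h_\eta$ has mean zero, so $|h_\eta|\leq t_\eta$. Taylor's formula gives:
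$$\widehat\varphi_\eta(0)=1-2\pi^2\int h_\eta^2+O(t_\eta^3).$$
As $\int h_\eta^2\geq2|\widehat h_\eta(1)|^2$, we obtain:
\begin{equation}\label{gain}
\prod_\eta|\widehat\varphi_\eta(0)|\leq\exp\big(-4\pi^2V+O(t\Sigma)\big).
\end{equation}
The function $\varphi_\eta-1-2\pi ih_\eta$ has variation $O(t_\eta^2)$. So, for $b\neq0$:
$$\Big|\frac{\widehat\varphi_\eta(b)}{\widehat\varphi_\eta(0)}\Big|\leq z_\eta(b):=2\pi|\widehat h_\eta(b)|+\frac{C_1t_\eta^2}{|b|}\leq\frac{2t_\eta}{|b|}.$$
Note that $z_\eta(-b)=z_\eta(b)$. For a vector $\vb$, put $z(\vb)=\prod_{b_\eta\neq0}z_\eta(b_\eta)$.

Expand each $\varphi^\sharp_\eta$ in its finite Fourier series, whose coefficients are bounded in absolute value by those of $\varphi_\eta$. The average over $x$ keeps only the vectors $\vb$ with $v_p(s(\vb))\geq n$. By (\ref{small}), each of these is zero or null, hence a sum of primitive vectors with disjoint supports. Thus:
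\begin{equation}\label{expand}
\frac{|I|}{\prod_\eta|\widehat\varphi_\eta(0)|}\leq\prod_{\vb\ \text{primitive}}(1+z(\vb))\leq\exp\Big(\sum_{k\geq2}Z_k\Big),
\end{equation}
where $Z_k$ is the sum of $z(\vb)$ over the primitive vectors of size $k$.

We first bound $Z_2$. In part 1) of Lemma \ref{two}, there are two choices of sign for each $\eta$, and each vector arises from both orderings of its entries. With the Cauchy--Schwarz inequality, this gives:
$$Z_2\leq\sum_{(b,b')\in\mathcal P}\sum_\eta z_\eta(b)z_{\eta'}(b')\leq\sum_{(b,b')\in\mathcal P}y(b)y(b'),$$
where $y(b)=2\pi\sqrt{V(b)}+C_1t\sqrt\Sigma/b$. By a) and part 2) of Lemma \ref{two}:
\begin{equation}\label{Z2}
Z_2\leq4\pi^2V\cdot\frac{\pi^2}{18}+O(t\Sigma\LL^2).
\end{equation}

Now let $k\geq3$. If $\vb$ has size $k$, the inequality of the arithmetic and geometric means gives:
$$z(\vb)\leq2^kw(\vb)\prod_{b_\eta\neq0}t_\eta\leq2^kt^{k-2}w(\vb)\cdot\frac1k\sum_{b_\eta\neq0}t_\eta^2.$$
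By transitivity, the sum of $w(\vb)$ over the primitive vectors of size $k$ whose support contains a given $\eta$ is $kA_k/m$. So Proposition \ref{count} yields:
$$Z_k\leq2^kt^{k-2}\,\Sigma\,\frac{A_k}m\leq(2e^2)^kWR\,(tR)^{k-2}\,\Sigma.$$
By (\ref{small}) we have $tR\ll\LL^{-2}$. Summing the geometric series, we get:
\begin{equation}\label{Zk}
\sum_{k\geq3}Z_k\ll\LL\,tR^2\,\Sigma.
\end{equation}

By (\ref{small}) and b), the quantities $t\Sigma\LL^2$ and $\LL tR^2\Sigma$ are both $O(V/\LL)$. Combining (\ref{gain}), (\ref{expand}), (\ref{Z2}) and (\ref{Zk}), we find:
$$|I|\leq\exp\Big(-4\pi^2\Big(1-\frac{\pi^2}{18}\Big)V+O(V/\LL)\Big)\leq e^{-V}.\ \diamondsuit$$

\section{Application to Kubota--Leopoldt $p$-adic $L$-functions}

Let $\theta\neq1$ be an even character of the first kind. Write $\theta=\chi\omega^{\delta+1}$, where $\chi$ is primitive of conductor $d$ prime to $p$. The character $\psi=\chi\omega^\delta$ is odd. Let $E$ be the field generated by its values; it contains the values of $\chi$ and of $\omega^\delta$. Let $\mathfrak p$ be the prime of $E$ determined by our $p$-adic embedding. We put $g=[E:\Q]$, and we let $r$ be the residue degree of $\mathfrak p$.

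Let $((y))$ be the odd periodic function equal to $y-1/2$ on $(0,1)$ and to $0$ at $0$. We set:
$$B_\chi(y)=\sum_{a\bmod d}\chi(a)\Big(\!\Big(y+\frac ad\Big)\!\Big),$$
$$H_\chi(y)=6B_\chi(y)-3\overline\chi(2)B_\chi(2y)-2\overline\chi(3)B_\chi(3y)+\overline\chi(6)B_\chi(6y).$$
We write $\tau(\chi)$ for the Gauss sum, so that $|\tau(\chi)|=\sqrt d$.

\begin{Lemma}\label{H}
Let $p\geq5$.\par
\noindent 1) For $b\neq0$, $\widehat B_\chi(b)=-\tau(\chi)\overline\chi(b)/(2\pi ib)$. We have $\widehat H_\chi(b)=6\widehat B_\chi(b)$ if $\gcd(b,6)=1$, and $\widehat H_\chi(b)=0$ otherwise.\par
\noindent 2) $H_\chi$ has variation at most $48d$, and $H_\chi(-y)=-\chi(-1)H_\chi(y)$.\par
\noindent 3) For $y\in G_n\setminus\{0\}$, we have $dH_\chi(y)\in\Z[\chi]$.
\end{Lemma}
\Proof Assertions 1) and 2) follow from the Fourier series of $((y))$, which is odd and has variation $2$. In 3), none of the arguments of $((\cdot))$ is an integer. If $d>1$, then $\sum_a\chi(a)=0$, so that:
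$$B_\chi(y)=\sum_{a=1}^d\chi(a)\Big(\frac ad-\Big\lfloor y+\frac ad\Big\rfloor\Big).$$
If $d=1$, then $H_\chi(y)=-1-6\lfloor y\rfloor+3\lfloor2y\rfloor+2\lfloor3y\rfloor-\lfloor6y\rfloor$. $\diamondsuit$

\medskip
The next lemma is the classical criterion used in \cite{FW}.

\begin{Lemma}\label{crit}
Let $p\geq5$ and $n\geq1$, and assume that $\lambda(\theta)\geq p^{n-1}$. Then, for all $x\in G_n\setminus\{0\}$:
$$\Theta(x):=\sum_{\eta\in\mu_{p-1}}\omega^\delta(\eta)B_\chi(\eta x)$$
is $\mathfrak p$-integral and divisible by $\mathfrak p$, and:
$$2d\sum_{\eta\in S}\omega^\delta(\eta)H_\chi(\eta x)\in\mathfrak p.$$
\end{Lemma}
\Proof We may assume that $x$ has order $p^n$. Put $i(u)=\log_p(u)/\log_p(1+pd)$. By the construction of $f(T,\theta)$ (\cite{WAS}, Section 7.2):
$$f(T,\theta)\equiv-\sum_{0<u<dp^n,\ \gcd(u,dp)=1}\frac u{dp^n}\,\psi(u)(1+T)^{-i(u)}$$
modulo $(1+T)^{p^{n-1}}-1$. This last polynomial reduces to $T^{p^{n-1}}$ modulo $\mathfrak p$. So the hypothesis says that, for each $u_0$ prime to $p$, the sum of $u\psi(u)/dp^n$ over $u\equiv\eta u_0\pmod{p^n}$, $\eta\in\mu_{p-1}$, is divisible by $\mathfrak p$.

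Since $\psi$ is odd, we can replace $u/dp^n$ by $((u/dp^n))$ in this sum. Choose $u_0$ so that $x$ is the class of $u_0/dp^n$ in $\Q_p/\Z_p$. Then $u/dp^n=\eta x+a/d$ in $\R/\Z$, with $u\equiv ap^n\pmod d$. Thus the sum is equal to:
\begin{equation}\label{coef}
\chi(p)^n\omega^\delta(u_0)\Theta(x).
\end{equation}
This proves the first assertion. Apply it to $x,2x,3x,6x$. By Lemma \ref{H}, $\omega^\delta(\eta)H_\chi(\eta x)$ is unchanged under $\eta\mapsto-\eta$ and lies in $d^{-1}\Z[\psi]$. The second assertion follows. $\diamondsuit$

\medskip
Our main theorem is the following.

\begin{Theorem}\label{main}
Let $p$ be an odd prime.\par
\noindent 1) With the notations above:
$$\lambda(\theta)<\exp\big(C\,d^{3/2}g\;p^{1-r/(2g)}(\log p)^7\big).$$
2) Arrange the invariants of the even non-trivial characters of ${\rm Gal}(\Q(\zeta_p)/\Q)$ in decreasing order, $\lambda_1\geq\lambda_2\geq\cdots$. Then, for $1\leq k\leq(p-3)/2$:
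$$\lambda_k<\exp\big(C\,p^{1-k/(p-1)}(\log p)^7\big).$$
\end{Theorem}
\Proof For $p<p_0$, both assertions follow from (\ref{ang}). We assume that $p\geq p_0$.

\noindent 1) Let $\mathfrak D$ be the different of $E$, and let $\sigma$ run through the $g$ complex embeddings of $E$. By Minkowski's theorem, there is a non-zero $\alpha\in\mathfrak p^{-1}\mathfrak D^{-1}$ with $\max_\sigma|\sigma\alpha|\leq p^{-r/g}$. After multiplying $\alpha$ by an integer, we may also assume that this maximum is at least $\frac12p^{-r/g}$. Put:
$$\Phi(\alpha)=\sum_{\eta\in S}\Big|\sum_\sigma\sigma\big(\alpha\,\omega^\delta(\eta)\big)\tau(\chi^\sigma)\Big|^2.$$
The embeddings $\sigma$ restrict to distinct characters of the group of values of $\psi$. By orthogonality, the average of $\Phi(\alpha\xi)$, for $\xi$ in the group of values of $\chi$, is $md\sum_\sigma|\sigma\alpha|^2$. We replace $\alpha$ by the $\alpha\xi$ for which $\Phi$ is largest.

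For $\eta\in S$, define the real-valued function:
$$h_\eta(y)=2d\sum_\sigma\sigma\big(\alpha\,\omega^\delta(\eta)\big)H_{\chi^\sigma}(y).$$
By Lemma \ref{H}, we can take $t_\eta=t=96d^2\sum_\sigma|\sigma\alpha|$ in Theorem \ref{nonint}. Moreover:
$$V(b)=\Big(\frac{6d}{\pi b}\Big)^2\Phi\big(\alpha\overline\chi(b)\big)\quad\text{if }\gcd(b,6d)=1,$$
and $V(b)=0$ otherwise. The choice of $\alpha$ gives hypothesis a), and also:
$$V\geq\frac{36d^3m}{\pi^2}\sum_\sigma|\sigma\alpha|^2\geq\frac{36d^3m}{\pi^2g}\Big(\sum_\sigma|\sigma\alpha|\Big)^2.$$
So b) holds with $\gamma=1/(3000dg)$. We have $t\geq1/p$ and $t/\gamma\ll d^3g^2p^{-r/g}$.

Assume first that $t/\gamma\leq\LL^{-10}$, and put $n=\lceil3p\sqrt{t/\gamma}\,\LL^6\rceil$. If $\lambda(\theta)\geq p^{n-1}$, Lemma \ref{crit} gives, for all non-zero $x\in G_n$:
$$\sum_{\eta\in S}h_\eta(\eta x)\in{\rm Tr}_{E/\Q}(\alpha\mathfrak p)\subset{\rm Tr}_{E/\Q}(\mathfrak D^{-1})\subset\Z.$$
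This contradicts Theorem \ref{nonint}. Hence $\lambda(\theta)<p^{n-1}$, which gives the stated bound.

Assume now that $t/\gamma>\LL^{-10}$. Then $d^{3/2}g\,p^{1-r/(2g)}\LL^7$ is $\gg p\LL^2$, and it is at least $dp$ if $d>p$. In both cases it is $\gg p\log(pd)$, and the bound follows from (\ref{ang}).

\noindent 2) Let $\omega^{\delta_1+1},\dots,\omega^{\delta_k+1}$ be distinct characters with invariant at least $\lambda_k$. The $\delta_i$ are odd, so the families $(\eta^{\delta_i}\bmod p)_{\eta\in S}$ are linearly independent in $\mathbb F_p^S$. The inverse image of their span in $\Z^S$ is a lattice of index $p^{m-k}$. By Minkowski's theorem, it contains a non-zero element $(c_\eta)$ with $|c_\eta|\leq p^{1-k/m}$ for all $\eta$.

Let $H$ be the function $H_\chi$ for the trivial character, and put $h_\eta=c_\eta H/p$ and $t_\eta=48|c_\eta|/p$. By Lemma \ref{H}, hypotheses a) and b) hold with $\gamma=(16\pi)^{-2}$, and $1/p\leq t\leq48p^{-k/m}$. If $\lambda_k\geq p^{n-1}$, Lemma \ref{crit} shows that $\sum_\eta h_\eta(\eta x)\in\Z$ for all non-zero $x\in G_n$. We conclude as in 1), by Theorem \ref{nonint} if $t/\gamma\leq\LL^{-10}$, and by (\ref{ang}) otherwise. $\diamondsuit$

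\begin{Corollary}\label{cor}
Let $F$ be an imaginary abelian field. There is a constant $C_F$ such that, for every odd prime $p$:
$$\lambda_p^-(F)<\exp\big(C_F\,p^{1-1/[F:\Q]}(\log p)^7\big).$$
\end{Corollary}
\Proof By enlarging $C_F$, we may assume that $p$ divides neither the degree nor the conductor of $F$. The analytic class number formula (see \cite{WAS}, Section 7.3) gives:
$$\lambda_p^-(F)=\sum_\chi\lambda(\chi\omega),$$
where $\chi$ runs through the odd characters of $F$. For $\theta=\chi\omega$ we have $\psi=\chi$. The order of $\chi$ is even and divides $[F:\Q]$, so $2g\leq[F:\Q]$. Now apply part 1) of Theorem \ref{main}, with $r\geq1$. $\diamondsuit$

\medskip
For large $p$, the term $\lambda(\chi\omega)$ vanishes unless $\chi(p)=1$. The content of the corollary thus lies at the primes where there is a trivial zero, which include all those that split completely in $F$. For quadratic fields it is enough to look at the first layer.

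\begin{Theorem}\label{quad}
Let $F$ be a quadratic field of conductor $d$. Then $\lambda_p(F)<p$ as soon as:\par
\noindent 1) $p\geq Cd^2(\log d)^{12}$, if $F$ is imaginary;\par
\noindent 2) $p\geq Cd(\log d)^2$, if $F$ is real.
\end{Theorem}
\Proof We may assume that $p\nmid6d$. Suppose that $\lambda_p(F)\geq p$. Let $\chi$ be the character of $F$, and put $\ell=\log(dp)$. Let $\rho$ run through the $p-1$ characters of order $p$ and conductor $p^2$. The characters $\chi\rho$ are not real, so $1/\ell\ll|L(1,\chi\rho)|\ll\ell$ (\cite{MV}, Theorem 11.4).

\noindent 1) Here $\lambda_p(F)=\lambda(\chi\omega)$. In this part, $\E$ is the average over the $x\in G_2$ of order $p^2$. The function $\Theta$ of Lemma \ref{crit} is invariant under $\mu_{p-1}$, which has $p$ orbits on these $x$. By (\ref{coef}), the sum of $\Theta$ against $\rho$ over the orbits has absolute value $|B_{1,\chi\rho}|=p\sqrt d\,|L(1,\chi\rho)|/\pi$. By Parseval's formula:
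$$\E\,\Theta^2\gg dp/\ell^2.$$

For $x\in G_2$, write $B_\chi(x)=\sum_{|b|<p^2/2}\beta(b)\ee(bx)$, where $\beta(b)=\sum_j\widehat B_\chi(b+jp^2)$. The sequence $j\mapsto\chi(b+jp^2)$ has period $d$ and mean zero. By partial summation, the terms with $j\neq0$ contribute $O(\sqrt d\,\ell/p^2)$ to $\beta(b)$. Hence:
$$\sum_b|\beta(b)|\ll\sqrt d\,\ell,\qquad\sum_{p\mid b}|\beta(b)|\ll\sqrt d\,\ell/p.$$
We have $\Theta(x)=\sum_b\beta(b)\mathcal H(bx)$, where $\mathcal H(x)=\sum_{\eta\in\mu_{p-1}}\ee(\eta x)$ is Heilbronn's sum. D.~R.~Heath-Brown and S.~Konyagin proved that $\E|\mathcal H|^4\ll p^{5/2}$ (\cite{HBK}, Theorem 2). We use this for $p\nmid b$, and $|\mathcal H|\leq p$ for $p\mid b$. The triangle inequality gives:
$$\E\,\Theta^4\ll d^2\ell^4p^{5/2}.$$

Since $6B_{1,\chi}\in\Z$, the formula for $B_\chi$ in the proof of Lemma \ref{H} shows that $6\Theta(x)\in\Z$. By Lemma \ref{crit}, this integer is divisible by $p$. Therefore $p^2\Theta^2\leq36\,\Theta^4$. Comparing the two moments gives $p\ll d^2\ell^{12}$, that is, $p\ll d^2(\log d)^{12}$.

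\noindent 2) Let $F_n$ be the $n$th layer of the cyclotomic $\Z_p$-extension of $F$, and let $\iota$ be the automorphism of order two of $F_n$. Put $\Lambda=\Z_p[[T]]$ and $\zeta_n=\ee(1/dp^{n+1})$. Consider the norm-compatible units:
$$c_n=N_{\Q(\zeta_n)/F_n}(1-\zeta_n)^{1-\iota}.$$
Take the $\chi$-components of the usual Iwasawa modules: the semi-local units $\mathcal U$, the global units $\mathcal E$, the $p$-ramified module $\mathfrak X$ and the unramified module $X$. Class field theory gives an exact sequence:
$$0\to\mathcal U/\mathcal E\to\mathfrak X\to X\to0.$$
We use three known results.

\noindent- $\mathcal U$ is free of rank one over $\Lambda$ (\cite{GIL}).

\noindent- The quotient of $\mathcal U$ by $c=(c_n)$ has the same characteristic ideal as $\mathfrak X$ (\cite{GIL} and \cite{MW}).

\noindent- $\mathfrak X$ has no non-zero finite submodule (\cite{IWA}, Theorem 18).

\noindent It follows that $\mathcal E$ is free of rank one, and that $c$ is $P$ times a generator of $\mathcal E$, where $P$ generates the characteristic ideal of $X$. Since $\lambda_p(F)\geq p$, we have $P\in(p,(1+T)^p-1)$. Leopoldt's conjecture holds for $F_1$, so $c_1=\varepsilon^p$ for a unit $\varepsilon$ of $F_1$.

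Consider the function $\sigma\mapsto\log|c_1^\sigma|$ on ${\rm Gal}(F_1/F)$. By the classical formula for $L(1,\cdot)$, its sum against a character $\rho\neq1$ has absolute value $p\sqrt d\,|L(1,\chi\rho)|$. Its sum against the trivial character is $O(\sqrt d\,\ell)$. In particular $\varepsilon\neq\pm1$. By Parseval's formula, and since $\iota$ changes the sign of the logarithm, the mean of $(\log|\cdot|)^2$ over the conjugates of $c_1$ is $O(dp\ell^2)$. So the absolute logarithmic height of $\varepsilon$ is $O(\ell\sqrt{d/p})$.

But $\varepsilon$ is a totally real unit different from $\pm1$. By a theorem of A.~Schinzel (\cite{SCH}), its height is at least $\frac12\log\frac{1+\sqrt5}2$. Hence $p\ll d\ell^2$, that is, $p\ll d(\log d)^2$. $\diamondsuit$

\medskip
Theorem \ref{nonint} requires the summands to be small. For a single character $\psi$ whose order is comparable to $p$, the factor $p^{-r/g}$ can be close to $1$. This is why the argument does not reach every character of $\Q(\zeta_p)$. It is also why it does not bound the plus part by reflection, since that involves the characters $\psi=\chi\omega^{-1}$.

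\end{document}
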